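# Cutoff for the asymmetric exclusion process with open boundaries in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the asymmetric simple exclusion process on a $d$-dimensional box or cylinder of length $N$, with particle reservoirs on two opposite faces. For every $d$, every asymmetry and all reservoir rates in the high and low density phases, we prove cutoff at time $t_*N$. The constant $t_*$ is explicit and does not depend on $d$. It is the value that Gantert, Nestoridi and Schmid conjectured for the segment. In the two remaining phases the mixing time is superlinear. We also show that in the high and low density phases the stationary distribution is close in total variation to a product measure outside a boundary layer of polylogarithmic width. The proof uses neither exact formulas nor an ordering of the particles. It rests on a Lyapunov function that combines a weighted relative entropy with a one-sided transport distance.

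**Keywords:** Exclusion process, mixing times, cutoff, relative entropy, second class particles
**MSC 2020:** Primary: 60K35. Secondary: 60J27, 82C22

## 1 Introduction

A driven lattice gas between two reservoirs is a standard model of a system out of equilibrium. Gantert, Nestoridi and Schmid [6] asked how long such a system needs to reach its steady state. For the asymmetric exclusion process on a segment of length $N$, they showed that the mixing time has order $N$ in the high and low density phases, and they conjectured cutoff with an explicit constant. Elboim and Schmid [3] confirmed this for totally asymmetric jumps.

Both proofs are one-dimensional. The first compares second class particles through their order on the line, and the second uses last passage percolation. Once particles can pass each other, these tools are lost, and so is the matrix product description of the stationary distribution. We develop a different method, which gives the conjectured asymptotics in all dimensions.

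Let $V$ be a finite set, the **cross-section**, and let $\Lambda=\{1,\dots,N\}\times V$. A site $x=(k,z)$ lies in **layer** $k(x)=k$ and **lane** $z$. Its **depth** is $N-k$, and we write $x+e=(k+1,z)$. Particles change lanes at rates $\kappa(z,z')\ge0$, which we assume to be **balanced**:
$$\sum_{z'}\kappa(z,z')=\sum_{z'}\kappa(z',z)\qquad\text{for all }z\in V. \tag{1.1}$$
Fix $p\in(\frac12,1]$, $q=1-p$, and boundary rates $\alpha,\beta>0$ and $\gamma,\delta\ge0$. For pairs of sites, set $\kappa(x,x+e)=p$, $\kappa(x+e,x)=q$ and $\kappa((k,z),(k,z'))=\kappa(z,z')$, and let all other rates vanish. The **exclusion process with open boundaries** $(\eta_t)_{t\ge0}$ on $\{0,1\}^\Lambda$ has generator
$$\begin{aligned}\mathcal Lf(\eta)={}&\sum_{x,y}\kappa(x,y)\eta(x)(1-\eta(y))[f(\eta^{x,y})-f(\eta)]\\&+\sum_{k(x)=1}\big(\alpha(1-\eta(x))+\gamma\eta(x)\big)[f(\eta^x)-f(\eta)]\\&+\sum_{k(x)=N}\big(\delta(1-\eta(x))+\beta\eta(x)\big)[f(\eta^x)-f(\eta)].\end{aligned}$$
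Here $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and $\eta^x$ is $\eta$ with the value at $x$ flipped. The chain is irreducible. With $\mu$ its stationary distribution, the **$\varepsilon$-mixing time** is
$$t^N_{\rm mix}(\varepsilon)=\inf\Big\{t\ge0:\ \max_\eta\|\mathbb P_\eta(\eta_t\in\cdot)-\mu\|_{\rm TV}<\varepsilon\Big\}.$$

The cross-section may depend on $N$. Call two lanes adjacent if a jump between them is possible in at least one direction, and let $V(z,n)$ be the ball of radius $n$ around $z$. We assume that for some constant $D$ and all $N,z,n$,
$$|V|\le N^D,\qquad \sum_{z'}\kappa(z,z')\le D,\qquad |V(z,n)|\le(n+1)^D. \tag{1.2}$$
The main examples are:

- the cylinder, where $V=(\mathbb Z/N\mathbb Z)^{d-1}$ carries any fixed finite-range jump kernel, with or without drift;
- the box, where $V=\{1,\dots,N\}^{d-1}$ carries symmetric nearest-neighbor jumps;
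- the segment, where $V$ is a single point.

### 1.1 Main results

Let $v=p-q$ and $J(u)=vu(1-u)$. The reservoir densities $\rho_L$ and $\rho_R$ are, respectively, the smallest solution in $(0,1]$ and the largest solution in $[0,1)$ of
$$\alpha(1-u)-\gamma u=J(u)\qquad\text{and}\qquad\beta u-\delta(1-u)=J(u).$$
There are four regimes:

- the **low density phase**, where $\rho_L<\min(\frac12,1-\rho_R)$;
- the **high density phase**, where $\rho_R>\max(\frac12,1-\rho_L)$;
- the **coexistence line**, where $\rho_L=1-\rho_R<\frac12$;
- the **maximal current phase**, where $\rho_R\le\frac12\le\rho_L$.

All three theorems hold for every sequence of cross-sections satisfying (1.1) and (1.2).

#### 1.1.1 The high and low density phase

**Theorem 1.1.** *In the low density phase, for all $\varepsilon\in(0,1)$,*
$$\lim_{N\to\infty}\frac{t^N_{\rm mix}(\varepsilon)}N=t_*:=\frac{1-2\rho_L}{J(\max(\rho_R,\frac12))-J(\rho_L)}. \tag{1.3}$$
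*In the high density phase, the same holds with*
$$t_*:=\frac{2\rho_R-1}{J(\min(\rho_L,\frac12))-J(\rho_R)}. \tag{1.4}$$
*In particular, cutoff occurs in both phases.*

Put $a=(1-\rho_L)/\rho_L$, $b=\rho_R/(1-\rho_R)$ and $\hat a=\max(a,1)$. Then (1.4) reads
$$t_*=\frac{(b+1)(b-1)(\hat a+1)^2}{(b-\hat a)(b\hat a-1)(2p-1)},$$
which is the constant in [6, Conjecture 1.8].

Formula (1.3) is a mass balance. Started at density $1-\rho_L$, each lane has to lose $(1-2\rho_L)N$ particles. It gains particles at rate $J(\rho_L)$ and loses them at rate $J(\max(\rho_R,\frac12))$. The theorem says that once this excess has drained, the whole configuration is mixed, including the non-explicit boundary layer at the outflow face.

#### 1.1.2 The coexistence line and the maximal current phase

Linear mixing characterizes the two phases above.

**Theorem 1.2.** *On the coexistence line and in the maximal current phase, $t^N_{\rm mix}(\varepsilon)/N\to\infty$ for all $\varepsilon\in(0,\frac12)$.*

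#### 1.1.3 The stationary distribution

Let $\nu_u$ be the Bernoulli product measure of density $u$.

**Theorem 1.3.** *In the low density phase, there is $c>0$ such that for large $N$, the restrictions of $\mu$ and $\nu_{\rho_L}$ to the sites of depth at least $\log^{20}|\Lambda|$ have total variation distance at most $\exp(-c\log^2|\Lambda|)$. In the high density phase, the same holds for $\nu_{\rho_R}$ on the layers $k\ge1+\log^{20}|\Lambda|$.*

### 1.2 Open problems

We do not determine the order of the mixing time in Theorem 1.2. On the coexistence line, the number of particles should diffuse over a range of order $N|V|$, with variance of order $|V|$ per unit time. This suggests the following.

**Conjecture 1.4.** *For the $d$-dimensional box on the coexistence line, the mixing time has order $N^{d+1}$ and there is no cutoff.*

**Question 1.5.** *For $d\ge2$, what is the cutoff window in Theorem 1.1, and what is the order of the mixing time in the maximal current phase?*

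### 1.3 Related work

On the closed segment, cutoff for asymmetric exclusion is due to Labbé and Lacoin [10]. For open boundaries, the closest results are [6] and [3], and the latter is Theorem 1.1 for $|V|=1$, $p=1$ and $\gamma=\delta=0$. The one-dimensional maximal current phase and its boundary are studied in [18, 19, 4]. On general graphs, cutoff is understood for reversible symmetric exclusion, with reservoirs [16] and without [8].

For asymmetric exclusion with reservoirs in higher dimensions, Bahadoran [1] proved the hydrodynamic limit and the law of large numbers for the stationary density; see also [2]. Such results allow errors at $o(|\Lambda|)$ sites, so they give no upper bound on the mixing time. We know of no earlier proof of a linear upper bound for $d\ge2$. On the segment, versions of Theorem 1.3 follow from exact formulas [13, 21, 20], refining the work of Liggett [11]. The bound in [20] is exponential in the depth and hence sharper than ours in the setting it covers.

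We use several known ideas. Studying the entropy of a subregion through its boundary flux goes back to Holley [9] and Fritz [5]. The one-block estimate is from [7]. Counting discrepancies with a stationary copy is the microscopic Kruzhkov inequality of Rezakhanlou [15], adapted to reservoirs in [1]. The sequential coupling is Marton's [12], and exponential weights are classical for travelling waves [17].

In their usual form, these estimates have errors proportional to the volume. The new point here is that every error is bounded by a small multiple of the quantity being estimated. The estimates therefore remain useful when the expected number of discrepancies is far below one.

### 1.4 Outline of the paper

Section 2 collects couplings and entropy estimates, and Section 3 gives the lower bounds. Section 4 proves the upper bound. Its main input is Lemma 4.1, which says that the region where the law is a product measure advances at the speed of the shock. Applied on successively smaller scales, the lemma confines all second class particles to a thin layer, where they are absorbed. Lemma 4.1 is proved in Section 5. Two standard estimates are proved in the appendix.

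## 2 Preliminaries on the exclusion process

Throughout, $N$ is large, and
$$A=\log^2|\Lambda|,\qquad K=\lceil A^2\rceil,\qquad L=A^{10}.$$
Constants $C,c>0$ may depend on the rates and on parameters declared fixed. They depend on the cross-section only through $D$. A quantity is **negligible** if it is at most $e^{-cA}$. Multiplication by a power of $|\Lambda|$ preserves this property. An event holds **with overwhelming probability** if its complement has negligible probability.

### 2.1 The canonical coupling and product measures

Attach a Poisson clock of rate $\kappa(x,y)$ to each pair $(x,y)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. At boundary sites, clocks of rates $\alpha,\delta$ set the value to $1$, and clocks of rates $\gamma,\beta$ set it to $0$. All processes use the same clocks, and we nest the boundary clocks when the values of $\alpha$ or $\beta$ differ.

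This **canonical coupling** preserves the componentwise order, provided the larger process has the larger $\alpha$ and the smaller $\beta$. Two copies with equal rates that differ at one site continue to differ at one site, the position of a **second class particle**, until that particle is absorbed at a reservoir.

For $u\in(0,1)$, keep $\gamma,\delta$ fixed and put
$$\alpha_u=vu+\frac{\gamma u}{1-u},\qquad\beta_u=v(1-u)+\frac{\delta(1-u)}u.$$
These are the rates whose reservoir density is $u$. The first increases in $u$ and the second decreases. Let $\zeta^u$ be the process with rates $\alpha_u,\beta_u$ started from $\nu_u$. It is stationary, because the dynamics of each lane preserves $\nu_u$, and so does the dynamics of each layer by (1.1).

The **mirror map** $\tilde\eta(k,z)=1-\eta(N+1-k,z)$ gives a process of the same type. It has boundary rates $(\beta,\alpha,\delta,\gamma)$, transposed lane-changing rates, and reservoir densities $(1-\rho_R,1-\rho_L)$. It exchanges the high and low density phases, so we only treat the latter.

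### 2.2 Entropy and current

Fix $\rho\in(0,1)$ and let
$$s(u)=u\log\frac u\rho+(1-u)\log\frac{1-u}{1-\rho},\qquad Q(u)=\int_\rho^us'(y)J'(y)\,dy.$$
Then $2(u-\rho)^2\le s(u)\le C(u-\rho)^2$ and $|Q|\le s$. Since $s''J=v$, we also have $Q(u)=s'(u)J(u)-v(u-\rho)$.

Let $\eta=\eta_t$. Write $\Lambda_k$ for the first $k$ layers, $\mathcal F_k$ for the $\sigma$-field generated by $\eta$ on $\Lambda_k$, and $\mu^k$ for the law of $\eta$ on $\Lambda_k$. Let $H_k$ be the relative entropy of $\mu^k$ with respect to $\nu_\rho$, with $H_0=0$. For $k(x)=k$, define
$$g_x=\mathbb E[\eta(x)\mid\mathcal F_{k-1}],\qquad\pi_x=\mathbb E\big[\eta(x)\mid\eta(y),\ y\in\Lambda_k\setminus\{x\}\big].$$
The chain rule for entropy and Jensen's inequality give
$$\sum_{k(x)=k}\mathbb Es(g_x)\le H_k-H_{k-1}\le\sum_{k(x)=k}\mathbb Es(\pi_x). \tag{2.1}$$

The **current** across the edge $(x,x+e)$ is
$$j_x(\eta)=p\,\eta(x)(1-\eta(x+e))-q\,(1-\eta(x))\eta(x+e).$$
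For $k(x)<k$, the **Dirichlet form** of this edge is
$$\mathcal E_k(x)=\sum_{\chi\in\{0,1\}^{\Lambda_k}}\Big(\sqrt{\mu^k(\chi^{x,x+e})}-\sqrt{\mu^k(\chi)}\Big)^2.$$
It is nondecreasing in $k$, since taking marginals contracts the Hellinger distance. We set $\mathcal E(x)=\mathcal E_{k(x)+K}(x)$ if $k(x)+K<N$, and $\mathcal E(x)=0$ otherwise.

**Lemma 2.1.** *Suppose that $\alpha=\alpha_\rho$. For $t>0$ and $k<N$,*
$$\frac{dH_k}{dt}\le-\frac12\sum_{k(x)<k}\mathcal E_k(x)-\sum_{k(x)=k}\mathbb E\Big[Q(\pi_x)-\big(s(g_{x+e})-s(\pi_x)\big)_+\Big].$$

*Proof.* Let $f=d\mu^k/d\nu_\rho$, which is positive for $t>0$. Then $dH_k/dt=\mathbb E[\mathcal L\log f]$.

Let $\mathcal L^0$ be the part of $\mathcal L$ consisting of the left reservoir and the jumps within $\Lambda_k$, and apply its adjoint in $L^2(\nu_\rho)$ to the constant function $1$. An edge $(x,x+e)$ contributes $v(\eta(x+e)-\eta(x))$. The reservoir at $x$ contributes $v(\eta(x)-\rho)$. The lane changes contribute zero by (1.1). These terms telescope. With the inequality $y\log(y'/y)\le y'-y-(\sqrt{y'}-\sqrt y)^2$, we obtain
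$$\mathbb E[\mathcal L^0\log f]\le v\sum_{k(x)=k}\mathbb E[\pi_x-\rho]-\frac12\sum_{k(x)<k}\mathcal E_k(x).$$

For $k(x)=k$, filling $x$ increases $\log f$ by $s'(\pi_x)$. Hence the edge $(x,x+e)$ contributes $-\mathbb E[s'(\pi_x)j_x]$. We have
$$\mathbb E[j_x\mid\mathcal F_k]=\big[p\eta(x)(1-\pi_x)-q(1-\eta(x))\pi_x\big]+\big[p\eta(x)+q(1-\eta(x))\big](\pi_x-g_{x+e}).$$
Given the other sites of $\Lambda_k$, the first bracket has mean $J(\pi_x)$. The second bracket lies in $[0,1]$, and $s'(\pi)(g-\pi)\le s(g)-s(\pi)$ by convexity. The formula for $Q$ completes the proof. ∎

### 2.3 Block estimates

Cut each lane into consecutive **blocks** of $K$ sites, starting from the left and ignoring the remainder. A superscript $I$ denotes the average over the block $I$, as in $\eta^I$ or $j^I$. We write $I^+$ for the next block to the right. The next two lemmas are proved in the appendix.

**Lemma 2.2.** *(a) Let $\mathcal S$ be generated by the values of $\eta$ on a subset of $\Lambda_{k(x)}\setminus\{x\}$. If $k(x)+n+K\le N$, then*
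$$\mathbb E\Big[\mathbb E[\eta(x)-\eta(x+ne)\mid\mathcal S]^2\Big]\le n\sum_{i=0}^{n-1}\mathcal E(x+ie).$$
*(b) Let $I\subseteq\Lambda_{N-K-1}$ be a block and $\mathcal A$ an event determined by $\eta^I$. Then*
$$\mathbb E\big[|j^I(\eta)-J(\eta^I)|\,\mathbf 1_{\mathcal A}\big]\le CK^{-1/2}\,\mathbb P(\mathcal A)+CK^2\sum_{x\in I}\mathcal E(x).$$

**Lemma 2.3.** *Let $\mathcal B$ be a set of configurations determined by the last $n$ layers, with $\nu_\rho(\mathcal B)\le\frac12$. Then for all $R\geq 0$,*
$$\mathbb P(\zeta^\rho_t\in\mathcal B\text{ for all }t\le R)\le e^{-cR/n^2}.$$

## 3 Lower bounds on the mixing time

We write $|\eta|$ for the number of particles.

**Lemma 3.1.** *Let $\rho<\frac12$, $\alpha=\alpha_\rho$ and $\rho_R\le1-\rho$, and put $\hat\rho=\max(\rho_R,\frac12)$. If $\eta_0\sim\nu_{1-\rho}$, then for fixed $\tau>0$,*
$$\frac{|\eta_{\tau N}|}{|\Lambda|}\ge1-\rho-\tau\big(J(\hat\rho)-J(\rho)\big)-o(1)\quad\text{in probability}.$$

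*Proof.* Let $\eta'$ and $\eta''$ start from $\eta_0$ and have rates $(\alpha,\beta_{1-\rho})$ and $(\alpha_{1-\rho},\beta)$, respectively. Both dominate $\eta$. Therefore the net inflow of $\eta$ at the left face is at least that of $\eta'$, and the net outflow of $\eta$ at the right face is at most that of $\eta''$.

Apply Lemma 2.1 to $\eta'$ with $k=N-1$. Since $H_{N-1}\le C|\Lambda|$ and the last sum in the lemma is $O(|V|)$,
$$\int_0^{\tau N}\sum_x\mathcal E(x)\,dt\le C|\Lambda|. \tag{3.1}$$
For $k\le K^4$, the net inflow differs from the net number of jumps from layer $k$ to layer $k+1$ by at most $K^4|V|$. That number equals $\int_0^{\tau N}\sum_zj_{(k,z)}\,dt$ plus a martingale of variance at most $\tau|\Lambda|$. Average over $k\le K^4$, and use Lemma 2.2(b) and (3.1). The net inflow of $\eta'$ is then
$$K^{-3}\sum_{I\subseteq\Lambda_{K^4}}\int_0^{\tau N}J\big((\eta'_t)^I\big)\,dt+o(|\Lambda|),$$
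where the error is in $L^1$. We can couple so that $\zeta^\rho\le\eta'\le\zeta^{1-\rho}$, and $J\ge J(\rho)$ on $[\rho,1-\rho]$. So the inflow is at least $(\tau J(\rho)-o(1))|\Lambda|$.

The same argument applies to $\eta''$, with reference density $1-\rho$ and with $K^3$ consecutive blocks in each lane at depth between $K^4$ and $3K^4$. If $\hat\rho=\frac12$, then $J\le J(\hat\rho)$ everywhere. Otherwise $\eta''\ge\zeta^{\hat\rho}$, and $J$ decreases on $[\hat\rho,1]$. In both cases the outflow is at most $(\tau J(\hat\rho)+o(1))|\Lambda|$. ∎

*Proof of the lower bound in Theorem 1.1.* Take $\rho=\rho_L$ and $\tau<t_*$. By Lemma 3.1, the density $|\eta_{\tau N}|/|\Lambda|$ exceeds $\rho+c$ with probability tending to one. By Theorem 1.3, which is proved independently in Section 4, the density under $\mu$ converges to $\rho$. Hence the distance from equilibrium at time $\tau N$ tends to one. ∎

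*Proof of Theorem 1.2.* Fix $\tau$. On the coexistence line, take $\rho=\rho_L$. In the maximal current phase, take $\rho<\frac12$ so close to $\frac12$ that $1-\rho-\tau v(\frac12-\rho)^2>\frac12$, and note that $\alpha\ge\alpha_\rho$. In both cases, Lemma 3.1 and monotonicity give an initial law for which the density at time $\tau N$ exceeds $\frac12$ with probability tending to one. The mirror map gives an initial law for which it is below $\frac12$. One of the two resulting laws has distance at least $\frac12-o(1)$ from $\mu$. ∎

## 4 Upper bound in the high and low density phase

Sections 4.1 to 4.3 and Section 5 do not use (1.2). Their constants are uniform over all balanced cross-sections. This matters in Section 4.4, where we apply them to a smaller cylinder.

### 4.1 Propagation of the product measure

A shock from density $\rho$ up to density $m$ moves at speed $v(1-\rho-m)$. The following lemma says that the region where the law is $\nu_\rho$ advances at least this fast.

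**Lemma 4.1 (Front propagation).** *Fix $\rho<\frac12$, $\varepsilon>0$ and $C_0$. Let $\alpha=\alpha_\rho$, with an arbitrary right reservoir. Let $L\le r\le N$ and $T\le C_0r$. Suppose that a $2$-Lipschitz function $\psi:[0,T]\to(-\infty,N-\varepsilon r]$ and a function $m:[0,T]\to[\rho,1]$ satisfy:*

1. *the law of $\eta_0$ on the layers $k\le\psi(0)+\varepsilon r$ is $\nu_\rho$;*
2. *$\psi'(t)\le v(1-\rho-m(t))-\varepsilon$ for almost every $t$;*
3. *$\mathbb P(\eta^I_t>m(t))$ is negligible, uniformly over $t$ and over the blocks $I$ that meet a layer $k$ with $|k-\psi(t)|\le\varepsilon r$.*

*Then the law of $\eta_T$ on the layers $k\le\psi(T)$ has negligible total variation distance from $\nu_\rho$.*

Condition 1 is void if $\psi(0)+\varepsilon r\le0$. We prove the lemma in Section 5.

We will often use the following observation. If two ordered processes both have one-site marginals within a negligible error of $\rho$ on some region, then they agree on that region with overwhelming probability.

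For the rest of this section we are in the low density phase. We write
$$\rho=\rho_L,\qquad\hat\rho=\max(\rho_R,\tfrac12)<1-\rho,\qquad\zeta=\zeta^\rho.$$

### 4.2 The rarefaction fan and the shock

Condition 3 will come from the rarefaction fan that starts at the right face. For $u\in(\hat\rho,1)$, let $\xi^u$ have rates $\alpha_u,\beta_u$ and start from the full configuration. Say that the **fan bound** holds at scale $r$ up to time $C_0r$ if, for all fixed $u\in(\hat\rho,1)$ and $\varepsilon>0$ and all $t\le C_0r$, with overwhelming probability
$$\xi^u_t=\zeta^u_t\quad\text{at all sites of depth at most }v(2u-1)t-\varepsilon r. \tag{4.1}$$

**Lemma 4.2.** *Fix $C_0$ and let $L\le r\le N$. Then (4.1) holds with overwhelming probability on the sites of depth at most $N-\varepsilon r$. In particular, the fan bound holds if $C_0r\le N$.*

*Proof.* The mirror image of $\xi^u$ starts empty and has both reservoir densities equal to $1-u<\frac12$. Its law is therefore dominated by $\nu_{1-u}$ at all times. Apply Lemma 4.1 with $1-u$ in place of $\rho$, a small $\varepsilon'$ in place of $\varepsilon$, and
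$$m=1-u+\varepsilon',\qquad\psi(t)=\min\big\{(v(2u-1)-2\varepsilon')t,\ N\big\}-\varepsilon'r.$$
Conditions 1 and 2 are immediate, and condition 3 is Hoeffding's inequality. Since $\xi^u\ge\zeta^u$, the claim follows when $(2C_0+2)\varepsilon'\le\varepsilon$. ∎

We next follow the shock through the fan. Put $\hat y=\hat\rho-\rho>0$. For fixed $h>0$ and $0<\varepsilon<1-\rho-\hat\rho$, define
$$\Psi(\tau)=\max_{\hat y\le y\le1-\rho}\Big[(1-2\rho-y-\varepsilon)v\tau-\frac hy\Big]. \tag{4.2}$$
The maximizer $y(\tau)$ is the point of $[\hat y,1-\rho]$ closest to $\sqrt{h/(v\tau)}$. Thus $\Psi'(\tau)=v(1-2\rho-y(\tau)-\varepsilon)$, and $\Psi(\tau)\to\infty$ as $\tau\to\infty$. If $y(\tau)<1-\rho$, then $y(\tau)^2v\tau\ge h$, and hence
$$\tau\ge h\qquad\text{and}\qquad-\Psi(\tau)\le v\big(2\rho+2y(\tau)+\varepsilon-1\big)\tau. \tag{4.3}$$

**Lemma 4.3.** *Fix $0\le\tau_0<\tau_1$ with $\Psi<0$ on $[\tau_0,\tau_1]$, and fix $\varepsilon_0>0$. Assume the fan bound at scale $r\in[L,N]$ up to time $\tau_1r$. Let $\eta$ have left rate $\alpha$ and a fixed right rate that is at least $\min(\beta,\beta_\rho)$. Suppose that the law of $\eta_{\tau_0r}$ is $\nu_\rho$ on the sites of depth at least $(|\Psi(\tau_0)|-\varepsilon_0)r$. Then the law of $\eta_{\tau_1r}$ has negligible distance from $\nu_\rho$ on the sites of depth at least $|\Psi(\tau_1)|r$.*

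*Proof.* We apply Lemma 4.1 on $[\tau_0r,\tau_1r]$, with a small $\varepsilon'$ in place of $\varepsilon$ and with
$$\psi(t)=N+r\Psi(t/r),\qquad m(t)=\min\{1,\ \rho+y(t/r)+7\varepsilon/8\}.$$
Conditions 1 and 2 hold when $\varepsilon'\le\min(\varepsilon_0,v\varepsilon/8)$. Condition 3 is trivial when $m(t)=1$.

Suppose that $m(t)<1$. Let $u$ be a multiple of $\varepsilon/8$ with $u-\rho-y(t/r)\in[5\varepsilon/8,6\varepsilon/8]$. Only finitely many values of $u$ occur, and all lie in $(\hat\rho,1)$. By (4.3), the blocks in condition 3 have depth at most
$$v(2u-1)t-v\varepsilon hr/4+2\varepsilon'r\le v(2u-1)t-\varepsilon'r$$
when $\varepsilon'$ is small. By monotonicity and (4.1), we have $\eta_t\le\xi^u_t=\zeta^u_t$ on these blocks with overwhelming probability. Since $m(t)\ge u+\varepsilon/8$, Hoeffding's inequality gives condition 3. ∎

### 4.3 Shrinking the boundary layer

Given $r$, let $\eta^+$ have right rate $\min(\beta,\beta_\rho)$ and start from $\zeta_0$ with all sites of depth less than $r$ filled. Let $\eta^-$ have right rate $\max(\beta,\beta_\rho)$ and start from $\zeta_0$ with these sites emptied. Both have left rate $\alpha$. They enclose $\zeta$. They also enclose every copy of our process that initially agrees with $\zeta$ at depth at least $r$.

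**Lemma 4.4.** *There is $C_1$ such that for $L\le r\le N/C_1$ and each $t\in[C_1r,N^2]$, with overwhelming probability $\eta^+_t=\eta^-_t$ at all sites of depth at least $L$.*

*Proof.* In (4.2), take $h=1$ and $\varepsilon=(1-\rho-\hat\rho)/2$. Then $\Psi(0)=-1/(1-\rho)<-1$. Let $\tau_0=0$, and let $\tau_1$ be the first time at which $\Psi=-\frac12$.

Take $C_1$ large and $r'\in[L,2r]$. By Lemmas 4.2 and 4.3, the pair $\eta^\pm$ defined with $r'$ agrees at time $\tau_1r'$ at depth at least $r'/2$, with overwhelming probability. Since $\zeta$ is stationary, we may restart this construction at any time. So, up to a negligible probability, agreement with $\zeta$ at depth at least $r'$ implies agreement at depth at least $r'/2$ after a further time $\tau_1r'$.

Round $r$ up to the form $2^iL$ and halve repeatedly. This gives agreement at depth at least $L$ within time $4\tau_1r$. Steps with $r'\in[L,2L]$ preserve this agreement, and their durations can be chosen to add up to any given time of at least $\tau_1L$. The number of steps is at most $N^2$, so the errors add up to a negligible amount. ∎

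### 4.4 Absorption of the second class particles

**Lemma 4.5.** *Assume (1.2), and let $L\le r\le N/C_1$. If two copies of the process agree with $\zeta$ at time $0$ at depth at least $r$, then with overwhelming probability they agree everywhere at time $C_1r+\sqrt N$.*

A second class particle at depth $L$ could still need a time exponential in $L$ to leave, which is too long. We therefore apply Lemma 4.4 a second time, locally around the particle.

*Proof.* Join $\eta^-_0$ to $\eta^+_0$ by an increasing chain of configurations that differ in one site at a time, and run the process from each of them. It suffices to show that, for each consecutive pair, the second class particle $X$ is absorbed in time with overwhelming probability.

A disagreement at a given site persists for a unit of time with probability at least $c$. Integrating Lemma 4.4 over time therefore shows that, with overwhelming probability,
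$$\eta^+_t=\zeta_t=\eta^-_t\text{ at depth at least }L,\quad\text{for all }t\in[C_1r,C_1r+\sqrt N]. \tag{4.4}$$

*Step 1: Good local environments.* Let $T=C_1L$ and $n=\lceil C_2L\rceil$, where $C_2$ is a large constant. For a lane $z$, let $\Lambda^z$ consist of the last $n$ layers of the lanes in $V(z,n)$. We make $\Lambda^z$ an open cylinder by placing a reservoir with rates $\alpha,\gamma$ on its first layer and rebalancing its cross-section as follows.

For $z'\in V(z,n)$, let $o(z')$ be the total rate from $z'$ to lanes outside the ball, and $i(z')$ the total rate from those lanes to $z'$. By (1.1), $\sum o=\sum i$. If this sum is positive, add the rate $o(z')i(z'')/\sum o$ from $z'$ to $z''$. The resulting rates are balanced, and they differ from the original ones only between lanes at distance $n$ from $z$.

We have $n\le|\Lambda^z|\le(n+1)^{D+1}$. Put $\ell=\lceil\log^{20}((n+1)^{D+1})\rceil$, so that $\ell\le C(\log\log N)^{20}$. For a configuration $\chi$ on $\Lambda^z$, run the pair $\eta^\pm$ on $\Lambda^z$ from $\chi$ with the sites of depth less than $L$ filled and emptied. Call $\chi$ **good for $z$** if, with probability at least $\frac34$, this pair agrees at time $T$ at depth at least $\ell$. Lemma 4.4 for the cylinder $\Lambda^z$ and Markov's inequality give
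$$\nu_\rho(\text{not good for }z)\le4e^{-c\log^2n}. \tag{4.5}$$

*Step 2: Absorption from a good environment.* Suppose that at a stopping time $S$ the particle $X$ is in lane $z$, both copies agree with $\zeta$ at depth at least $L$, and $\zeta_S$ is good for $z$. We claim that $X$ is absorbed by time $S+T+1$ with conditional probability at least $e^{-C\ell^3}$.

From time $S$ on, run both copies also on $\Lambda^z$, sharing all common clocks. These local copies lie between the local pair $\eta^\pm$. So with probability at least $\frac34$ they agree at time $S+T$ at depth at least $\ell$.

Let the core of $\Lambda^z$ be the sites of depth at most $n/2$ in the lanes of $V(z,n/2)$. The true and local copies can differ in the core only if a time-ordered chain of at least $n/4$ clock rings leads there from the artificial boundary of $\Lambda^z$. By (1.2), this has probability at most $|\Lambda^z|(CT/n)^{n/4}$. The particle $X$ starts at depth less than $L$ and jumps at a bounded rate. For large $C_2$, it follows that with probability at least $\frac34$ there is no such chain and $X$ stays in the core.

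Hence, with probability at least $\frac12$, at time $S+T$ the particle has been absorbed or has depth less than $\ell$. In the latter case, consider the last $\ell$ sites of its lane. They are emptied in both copies by a fixed sequence of at most $\ell^2$ rings of rightward and exit clocks. With probability at least $e^{-C\ell^3}$, exactly this sequence rings at these sites during the next unit of time. This proves the claim.

*Step 3: Good environments occur often.* Let $R=n^3$, and cut the time interval in (4.4) into rounds of length $2R$. Let $\mathcal B_z$ be the set of configurations that fail to be good for some $z'\in V(z,R^2)$. By (1.2) and (4.5), $\nu_\rho(\mathcal B_z)\le\frac12$.

By Lemma 2.3, $\zeta$ stays in $\mathcal B_z$ throughout the first half of a given round with probability at most $e^{-cn}$, which is negligible. So with overwhelming probability this happens for no $z$ and no round. Also with overwhelming probability, $X$ makes at most $R^2$ jumps in every round.

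In each round, let $z$ be the lane of $X$ at the start, and let $S$ be the first time in the round with $\zeta_S\notin\mathcal B_z$. On the events just described and (4.4), the time $S$ lies in the first half of the round and satisfies the assumptions of Step 2, unless $X$ is already absorbed. By the strong Markov property, the probability that these events hold and $X$ survives is at most
$$\big(1-e^{-C\ell^3}\big)^{\lfloor\sqrt N/(2R)\rfloor}\le\exp\big(-N^{1/2-o(1)}\big).$$
This is negligible. ∎

### 4.5 Proof of Theorem 1.3 and of the upper bound in Theorem 1.1

We first show that the fan bound holds at scale $r=N$ on the whole cylinder. Fix $u$ and $\varepsilon$, and let $t_1=N/(v(2u-1))$. By Lemma 4.2, for any fixed $\varepsilon'>0$, the processes $\xi^u$ and $\zeta^u$ agree at time $t_1$ outside the first $\varepsilon'N$ layers, with overwhelming probability.

Their mirror images are two copies of a process in the low density phase, and one of them is the stationary product process. By Lemma 4.5, they agree everywhere from time $t_1+C\varepsilon'N$ on. Before this time, if $\varepsilon'$ is small compared with $\varepsilon$, the region in (4.1) has depth at most $N-\varepsilon'N$, and Lemma 4.2 applies. This proves the fan bound.

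Now let $\varepsilon>0$ be small, and take $h=1-2\rho$ in (4.2). At $\tau_0=1/(vh)$, the maximizer is $y=h$, and
$$\Psi(\tau_0)=-1-\varepsilon/h.$$
Thus, for $r=N$ and $\varepsilon_0=\varepsilon/h$, the assumption on the law at time $\tau_0N$ in Lemma 4.3 is void. Let $\tau_1$ be the first time after $\tau_0$ at which $\Psi=-\varepsilon$. Choosing $y=\hat y$ in (4.2) gives
$$\tau_1\le\frac{1-2\rho}{v\hat y(1-2\rho-\hat y-\varepsilon)}=t_*+O(\varepsilon),$$
because $v\hat y(1-2\rho-\hat y)=J(\hat\rho)-J(\rho)$.

Apply Lemma 4.3 to the process with right rate $\min(\beta,\beta_\rho)$ started full, and to the process with right rate $\max(\beta,\beta_\rho)$ started empty. With overwhelming probability they agree at time $\tau_1N$ at depth at least $\varepsilon N$. They enclose $\zeta$ and all copies of our process, so all of these agree there too.

Applying Lemma 4.4 to a copy started from $\mu$ now proves Theorem 1.3. By Lemma 4.5, the copies started full and empty coalesce by time $(\tau_1+C_1\varepsilon)N+\sqrt N$, with overwhelming probability. All other copies lie between these two. So the distance from equilibrium at that time is negligible, for every initial state. Letting $\varepsilon\to0$ gives the upper bound in Theorem 1.1. ∎

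## 5 Proof of the front propagation lemma

Perturbations of $\nu_\rho$ are of two kinds. Where the local density is close to $\rho$, entropy is carried to the right at speed about $J'(\rho)$. Where it is substantially larger, entropy may be carried to the left, but the excess particles move at least at the shock speed. We use one functional for each kind. The error that the second kind causes in the first functional is compensated by the decay of the second functional.

### 5.1 Two weighted functionals

Set
$$\sigma=\tfrac14\min(\varepsilon,J'(\rho)),\qquad\rho'=\rho+\sigma,\qquad\theta=A/r.$$
Since $r\ge A^{10}$, we have $\theta K^3\to0$. Define the weights
$$w_k=\frac1{1+e^{\theta(k-\psi(t))}},\qquad\omega_k=w_k(1-w_k).$$
They satisfy
$$\partial_tw_k=\theta\psi'\omega_k,\qquad w_k-w_{k+1}=\theta\omega_k(1+O(\theta)). \tag{5.1}$$
Both $w$ and $\omega$ change by a factor $1+O(\theta K)$ over $O(K)$ layers. We write $w_x=w_{k(x)}$, and $w_I$ for the weight of the first site of a block $I$, and likewise for $\omega$. Since $\psi\le N-\varepsilon r$, the weights of the last $10K$ layers are negligible. We add or drop bounded terms in these layers without comment.

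The two functionals are
$$H=\sum_{k<N}w_k(H_k-H_{k-1}),\qquad M=\min\ \mathbb E\sum_xw_x\big(\eta(x)-\zeta(x)\big)_+.$$
The minimum runs over all couplings of $\eta=\eta_t$ with a configuration $\zeta\sim\nu_{\rho'}$. We also need
$$\mathcal E=\sum_xw_x\mathcal E(x),\qquad Y=\sum_IK\omega_I\,\mathbb E(\eta^I-\rho')_+,\qquad\mathcal A_I=\{\eta^I>\rho'\}.$$

Call a quantity **small** if, for every fixed $\lambda>0$ and all large $N$, its absolute value is at most
$$\lambda(H+M)+C_\lambda K^3\mathcal E+e^{-cA},$$
uniformly in $t$, with $c$ independent of $\lambda$. Terms such as $|\Lambda|e^{-c_\lambda K}$ are small, since $K\ge A^2$.

**Lemma 5.1.** *The following estimates hold.*

*(a) $\sum_xw_x\mathbb E(\pi_x-g_{x+e})^2$ is small.*

*(b) $\sum_xw_x\mathbb Es(\pi_x)\le CH+\text{small}$.*

*(c) $\sum_IKw_I\mathbb P(\mathcal A_I)\le CH+\text{small}$.*

*(d) For $\tilde w=w$ and for $\tilde w=\omega$,*
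$$\sum_x\tilde w_x\mathbb E(\pi_x-\rho')_+\le\sum_IK\tilde w_I\mathbb E(\eta^I-\rho')_++\text{small}.$$

*Proof.* Let $\|\cdot\|$ denote the $L^2$ norm, and put $\mathcal E^*(x)=\sum_{i<2K}\mathcal E(x+ie)$. Then $\sum_xw_x\mathcal E^*(x)\le CK\mathcal E$.

(a) Let $k=k(x)$, $1\le n\le K$ and $y=x+ne$. Let $U$, $U'$ and $U''$ be the conditional expectations of $\eta(y)$ given the sites in $\Lambda_k$, in $\Lambda_k\setminus\{x\}$ and in $\Lambda_{k-1}$, respectively. By Lemma 2.2(a),
$$\|g_{x+e}-U\|^2\le K\mathcal E^*(x),\qquad\|\pi_x-U'\|^2\le K\mathcal E^*(x).$$
Moreover $\|U-U'\|\le\|U-U''\|$, because $U'$ is the orthogonal projection of $U$ onto a space containing $U''$.

Now fix $y$ and let $n$ vary, so that $x=y-ne$. The differences $U-U''$ are then distinct increments of the martingale $k\mapsto\mathbb E[\eta(y)\mid\mathcal F_k]$, stopped at $k=k(y)-1$. Their squared norms sum to at most $\|g_y-\rho\|^2\le\mathbb Es(g_y)$. Averaging over $n$ and using (2.1), we get
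$$\sum_xw_x\|\pi_x-g_{x+e}\|^2\le CK^2\mathcal E+\frac CKH+e^{-cA}.$$

(b) We have $s(\pi_x)\le C(\pi_x-g_{x+e})^2+Cs(g_{x+e})$. Apply (a) and (2.1).

(c) Along a block, the variables $\eta(x)-g_x$ are martingale differences. The inequalities of Azuma and Markov give
$$\mathbb P(\mathcal A_I)\le e^{-cK}+\mathbb P(g^I>\rho+\sigma/2)\le e^{-cK}+\frac CK\sum_{x\in I}\mathbb Es(g_x).$$
Sum over $I$ and use (2.1).

(d) For $x\in I$, let $U_x$ be the conditional expectation of $\eta^{I^+}$ given the sites in $\Lambda_{k(x)}\setminus\{x\}$. By Lemma 2.2(a), $\|\pi_x-U_x\|^2\le2K\mathcal E^*(x)$. Since $s(\pi_x)\ge2\sigma^2$ when $\pi_x>\rho'$, for every $\lambda>0$ we have
$$(\pi_x-\rho')_+\le(U_x-\rho')_++\lambda s(\pi_x)+C_\lambda(\pi_x-U_x)^2.$$
By Jensen's inequality, $\mathbb E(U_x-\rho')_+\le\mathbb E(\eta^{I^+}-\rho')_+$. Sum over $x$ and use (b). Replacing $\tilde w_x$ by $\tilde w_{I^+}$ causes a small error, by (c). ∎

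### 5.2 Evolution of the entropy

**Lemma 5.2.** *There is a constant $C_*$ such that for almost every $t$,*
$$\frac{dH}{dt}\le-\frac14\mathcal E+C_*\theta Y+\theta\cdot\text{small}.$$

*Proof.* Write $H=\sum_{k<N}W_kH_k$, where $W_k=w_k-w_{k+1}$ for $k<N-1$ and $W_{N-1}=w_{N-1}$. We apply Lemma 2.1 to each $H_k$.

Since $\mathcal E_k(x)$ is nondecreasing in $k$, the Dirichlet forms contribute at most
$$-\frac12\sum_x\mathcal E(x)\sum_{k\ge k(x)+K}W_k=-\frac12\sum_xw_{k(x)+K}\,\mathcal E(x)\le-\frac14\mathcal E.$$
Note that this term carries no factor $\theta$. By (2.1) and (5.1), the other terms, including the derivative of the weights, are at most
$$\theta\sum_x\omega_x\mathbb E\big[\psi'_+s(\pi_x)-Q(\pi_x)\big]+C\theta\sum_xw_x\mathbb E\Big[\theta s(\pi_x)+\big(s(g_{x+e})-s(\pi_x)\big)_+\Big]+e^{-cA}, \tag{5.2}$$
where $\psi'_+=\max(\psi',0)$.

For each $\lambda>0$ there is $C_\lambda$ such that
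$$s(g)\le(1+\lambda)s(\pi)+C_\lambda(\pi-g)^2\qquad\text{for all }\pi,g\in[0,1].$$
Indeed, this is clear when $|\pi-g|$ is bounded below. For $\pi$ near $\rho$, it holds because $\sqrt s$ is Lipschitz there. For $\pi$ away from $\rho$, it follows from the uniform continuity of $s$. By Lemma 5.1(a) and (b), the second sum in (5.2) is therefore small.

Condition 2 and $m\ge\rho$ give $\psi'\le J'(\rho)-\varepsilon$. By the choice of $\sigma$, it follows that $\psi'_+\le J'(\rho+2\sigma)$. Since $J'$ is decreasing, $Q(u)\ge J'(\rho+2\sigma)s(u)$ for all $u\in[0,\rho+2\sigma]$. Thus
$$\psi'_+s(u)-Q(u)\le C\,\mathbf 1\{u>\rho+2\sigma\}\le C_*(u-\rho')_+.$$
Lemma 5.1(d) with $\tilde w=\omega$ bounds the first sum in (5.2) by $C_*Y+\text{small}$. ∎

### 5.3 Evolution of the transport distance

**Lemma 5.3.** *For almost every $t$,*
$$\frac{dM}{dt}\le-\frac\varepsilon2\theta Y+\theta\cdot\text{small}.$$

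*Proof.* The function $M$ is Lipschitz in $t$. Fix $t$ and an optimal coupling $(\eta,\zeta)$, and write
$$B=(\eta-\zeta)_+,\qquad G=(\zeta-\eta)_+$$
for the two kinds of discrepancies.

*Step 1: The optimal coupling is almost ordered.* Consider first a different coupling. Reveal the sites one at a time, layer by layer, and use a common uniform variable for $\eta(x)$ and $\zeta(x)$. Given the earlier sites, the probability that $\eta(x)=1$ is a conditional expectation of $\pi_x$. By Jensen's inequality and Lemma 5.1(d),
$$M\le\sum_xw_x\mathbb E(\pi_x-\rho')_+\le\sum_IKw_I\mathbb E(\eta^I-\rho')_++\text{small}. \tag{5.3}$$

Return to the optimal coupling. Since $B^I-G^I=\eta^I-\zeta^I$, we have the identity
$$Z_I:=B^I\mathbf 1_{\mathcal A_I^c}+G^I\mathbf 1_{\mathcal A_I}=B^I-(\eta^I-\rho')_++(\zeta^I-\rho')\mathbf 1_{\mathcal A_I}.$$
Concentration under $\nu_{\rho'}$ gives, for every $\lambda>0$,
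$$\mathbb E\Big[\big(|\zeta^I-\rho'|+|j^I(\zeta)-J(\rho')|\big)\mathbf 1_{\mathcal A_I}\Big]\le\lambda\mathbb P(\mathcal A_I)+Ce^{-c_\lambda K}. \tag{5.4}$$
Also, $\sum_IKw_I\mathbb EB^I$ equals $M$ up to a small error. Combining this with (5.3), (5.4) and Lemma 5.1(c), and using $Z_I\ge0$, we conclude that
$$\sum_IKw_I\,\mathbb EZ_I\quad\text{is small}. \tag{5.5}$$

*Step 2: The current of the discrepancies.* Evolve the optimal pair by the canonical coupling, giving $\zeta$ the rates $\alpha_{\rho'},\beta_{\rho'}$. This produces admissible couplings at later times, so the derivative of their cost bounds $dM/dt$ from above.

Lane changes do not increase the number of $B$-discrepancies in a layer. The left reservoir creates none, because $\alpha\le\alpha_{\rho'}$. The right reservoir has negligible weight. If an edge $(x,x+e)$ carries both kinds of discrepancies, any jump along it removes both. If it carries no $G$-discrepancy, the current of $B$ across it is $j_x(\eta)-j_x(\zeta)$. Accordingly, put
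$$i_x=\big(j_x(\eta)-j_x(\zeta)\big)\mathbf 1\{G(x)=G(x+e)=0\}.$$
Then
$$|i_x|\le B(x)+B(x+e),\qquad|i_x-j_x(\eta)+j_x(\zeta)|\le G(x)+G(x+e).$$
By (5.1), and since $\theta KM$ is small,
$$\frac{dM}{dt}\le\theta\sum_IK\omega_I\,\mathbb E\big[\psi'B^I-i^I\big]+\theta\cdot\text{small}. \tag{5.6}$$

On $\mathcal A_I^c$, we have
$$|\psi'B^I-i^I|\le CZ_I+Z_{I^+}+K^{-1}\mathbf 1_{\mathcal A_{I^+}},$$
where the last two terms account for the first site of $I^+$. By (5.5) and Lemma 5.1(c), these blocks make a small contribution to the sum in (5.6).

On $\mathcal A_I$, we use $J(u)-J(\rho')=v(1-\rho'-u)(u-\rho')$ to obtain
$$\begin{aligned}\psi'B^I-i^I={}&(\eta^I-\rho')\big[\psi'-v(1-\rho'-\eta^I)\big]\\&+O\Big(Z_I+K^{-1}+|\zeta^I-\rho'|+|j^I(\zeta)-J(\rho')|+|j^I(\eta)-J(\eta^I)|\Big).\end{aligned}$$
The second line makes a small contribution, by (5.4), (5.5), Lemma 2.2(b) and Lemma 5.1(c).

If $\eta^I\le m(t)$, condition 2 bounds the square bracket by $-\varepsilon+v\sigma\le-\varepsilon/2$. Finally, $\omega_I\mathbb P(\eta^I>m(t))$ is negligible for every block. Within distance $\varepsilon r$ of $\psi(t)$ this is condition 3, and elsewhere $\omega_I\le e^{-\varepsilon A}$. So the sum in (5.6) is at most $-\frac\varepsilon2Y+\text{small}$. ∎

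### 5.4 Proof of Lemma 4.1

Let $\Phi=H+(2C_*/\varepsilon)M$. The terms involving $Y$ in Lemmas 5.2 and 5.3 cancel. Since $\theta K^3\to0$, for every fixed $\lambda>0$ and all large $N$,
$$\frac{d\Phi}{dt}\le-\frac14\mathcal E+\theta\big(\lambda\Phi+C_\lambda K^3\mathcal E\big)+e^{-cA}\le\lambda\theta\Phi+e^{-cA},$$
where $c$ does not depend on $\lambda$.

By condition 1, we have $H_k=0$ at time $0$ for all $k\le\psi(0)+\varepsilon r$, and we can couple $\eta_0\le\zeta$ on these layers. All other layers have weight at most $e^{-\varepsilon A}$. So $\Phi(0)$ is negligible. Since $\theta T\le C_0A$, Gronwall's inequality gives
$$\Phi(T)\le e^{\lambda C_0A}\big(\Phi(0)+Te^{-cA}\big),$$
which is negligible once $\lambda$ is small enough.

At time $T$ we have $w_k\ge\frac12$ for $k\le\psi(T)$, and hence $H_k\le2\Phi(T)$ for these $k$. Pinsker's inequality finishes the proof. ∎

## A Appendix

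### A.1 Proof of Lemma 2.2

(a) Let $y=x+ie$ with $0\le i<n$. Fix a value of the conditioning variables, and let $\varphi^2$ be the restriction of $\mu^{k(y)+K}$ to the configurations with this value. Neither $y$ nor $y+e$ is conditioned on, so this set of configurations is invariant under exchanging these two sites. By the Cauchy–Schwarz inequality,
$$\Big(\sum_\chi\big(\chi(y)-\chi(y+e)\big)\varphi(\chi)^2\Big)^2\le\sum_\chi\varphi(\chi)^2\cdot\sum_\chi\big(\varphi(\chi^{y,y+e})-\varphi(\chi)\big)^2.$$
Divide by $\sum\varphi^2$ and sum over the values of the conditioning variables. This gives
$$\mathbb E\big[\mathbb E[\eta(y)-\eta(y+e)\mid\mathcal S]^2\big]\le\mathcal E(y).$$
Now sum the differences over $i$ and apply the Cauchy–Schwarz inequality again.

(b) Dropping the edge that leaves $I$ changes $j^I$ by $O(1/K)$. Let $\varphi^2$ be the law of $\eta$ on $I$, and let $\bar\varphi$ be the average of $\varphi$ over the configurations with the same number of particles. Symmetric exclusion on a segment of $K$ sites has spectral gap at least $cK^{-2}$, uniformly in the number of particles [14]. Hence
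$$\sum(\varphi-\bar\varphi)^2\le CK^2\sum_{x\in I}\mathcal E(x).$$
The measure $\bar\varphi^2$ is uniform on the configurations with a given number of particles, and it gives them at most the mass that $\varphi^2$ does. Under such a uniform measure, $j^I$ has mean $J(\eta^I)+O(1/K)$ and variance $O(1/K)$. The claim follows from $\varphi^2\le2\bar\varphi^2+2(\varphi-\bar\varphi)^2$. ∎

### A.2 Proof of Lemma 2.3

Write $\nu=\nu_\rho$, and let $\mathcal L$ be the generator of $\zeta^\rho$. Since $\nu$ is invariant, $-\nu(f\mathcal Lf)$ is half the sum of the squared increments of $f$, weighted by $\nu$ and the rates.

To flip a site in the last $n$ layers, move its value to the right face by exchanges along its lane, flip it there, and move it back. This takes fewer than $2n$ steps and changes the weight under $\nu$ by a bounded factor. Together with the Efron–Stein inequality, it gives
$$\nu\big(\operatorname{Var}_\nu(f\mid\mathcal F_{N-n})\big)\le-Cn^2\,\nu(f\mathcal Lf).$$
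Suppose that $f$ vanishes outside $\mathcal B$. The set $\mathcal B$ is independent of $\mathcal F_{N-n}$ and has probability at most $\frac12$, so the left-hand side is at least $\frac12\nu(f^2)$.

Apply this to $f_t(\chi)=\mathbb P_\chi(\zeta^\rho_{t'}\in\mathcal B\text{ for all }t'\le t)$. We obtain
$$\frac d{dt}\nu(f_t^2)=2\nu(f_t\mathcal Lf_t)\le-cn^{-2}\nu(f_t^2).$$
Since $\nu(f_R)\le\nu(f_R^2)^{1/2}$, the lemma follows. ∎
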